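\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath,bm}
\newtheorem{prop}{Proposition}
\newtheorem{theoreme}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\JP}{\bm\Psi}
\newcommand{\Jp}{\bm\varphi}
\newcommand{\JF}{\bm F}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{The nonlinear stage of the transverse instability\\ of the KP-I line soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large time behaviour of the solutions of the KP-I equation in the plane which start from generic small compactly supported perturbations of a line soliton. The soliton is torn open at an explicit speed, and the missing part is replaced by two curved chains of lumps. The shape of this pattern does not depend on the perturbation.
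\end{abstract}

\section{Introduction}

We consider the KP-I equation
\begin{equation}\label{KP}
(u_t+6uu_x+u_{xxx})_x=3u_{yy},\qquad (x,y)\in\R^2,
\end{equation}
and its line soliton $Q(x-4t)$, where $Q=2\sech^2x$. This is the basic example of transverse instability \cite{KP}. A perturbation of transverse wave number $0<k<1$ grows at the rate $4k\sqrt{1-k}$, see \cite{Z,APS}. The existence of such modes also follows from the general criterion of Rousset and Tzvetkov \cite{RT}, who proved that they lead to nonlinear instability \cite{RT1}. For perturbations periodic in $y$ the stability threshold is known \cite{RT2,Y}.

These results follow the solution until it leaves a small neighbourhood of the soliton. Our aim is to find out what it becomes afterwards. Explicit solutions, periodic in $y$, show a line soliton emitting a chain of lumps \cite{Z,MT,PS}, and lumps are also seen in numerical experiments \cite{KS}. It is suggested in \cite{LGZZ} that a line soliton eventually turns into an expanding cloud of lumps. To our knowledge, no description of the large time behaviour has been proved for localized perturbations of general shape. We give one here.

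Set
$$X=\frac xt,\qquad Y=\frac yt,\qquad \theta(p)=px+ip^2y-4p^3t .$$
When $Y^2<12X$, the phase $\theta$ has one critical point in the right half-plane,
$$p_*=\alpha+\frac{iY}{12},\qquad \alpha=\frac{\sqrt{12X-Y^2}}{12}.$$
In the $(X,Y)$ plane we shall use two half-lines, an arc of parabola and two curves:
$$L=\{X=4,\ |Y|>4\sqrt3\},\qquad P=\{Y^2=12X,\ |Y|\le4\sqrt3\},$$
$$\Gamma=\big\{X=4+8\alpha^3,\ \ |Y|=4\sqrt3\,(1-\alpha)\sqrt{1+2\alpha},\ \ 0<\alpha<1\big\}.$$
The two branches of $\Gamma$ join the end points $(4,\pm4\sqrt3)$ of $L$ to the point $(12,0)$. Our result is the following.

\begin{theoreme}\label{main}
Let $V\in C_c^\infty(\R^2)$ be real, with $\int_{\R^2}Q\,\partial_xV\neq0$, and let $\eps\ne0$ be small enough. Then \eqref{KP} has a unique solution such that
$$u(0)=Q+\eps\,\partial_xV,\qquad u-Q(x-4t)\in C([0,\infty);H^3(\R^2)).$$
There are a finite set $Z\subset\R^2$ and a function $a$, meromorphic in $\{\re p>0,\ \im p\ne0\}$, such that every point $(X_0,Y_0)\notin P\cup Z$ has a neighbourhood on which the following holds, uniformly in $(X,Y)$, as $t\to+\infty$.
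\begin{enumerate}
\item If $(X_0,Y_0)\notin L\cup\Gamma$, then $u\to0$.
\item If $(X_0,Y_0)\in L$, then $u=Q(x-4t-d(t,y))+o(1)$, with $|d|\le C|\eps|$.
\item If $(X_0,Y_0)\in\Gamma$, then
\begin{equation}\label{chain}
u=2\partial_x^2\log\Big(\cosh\xi+\frac{2\sqrt\alpha}{|1+p_*|}\cos\eta\Big)+o(1),
\end{equation}
where the real functions $\xi$ and $\eta$ are defined by
$$e^{\xi+i\eta}=\frac{\alpha\sqrt{96\pi t}}{a(p_*)}\,\frac{1+p_*}{|1+p_*|}\,e^{\theta(1)-\theta(p_*)} .$$
\end{enumerate}
\end{theoreme}

On bounded sets of $(x,y)$ the functions $\xi,\eta$ are asymptotically affine, and \eqref{chain} is a periodic chain of lumps of the kind found by Zaitsev \cite{Za}, see also \cite{LGZZ}. Thus the soliton disappears in the region $|y|<4\sqrt3\,t$ and survives outside it. It is replaced by an arrowhead made of a number of lumps of order $t$, whose tip moves three times as fast as the soliton. The shape of the arrowhead, and the size and spacing of its lumps, are independent of $V$ and $\eps$. The perturbation only enters \eqref{chain} through the shift given by $a(p_*)$.

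The perturbation is written as an $x$-derivative because of the usual zero mass constraint of the KP equations. The assumption on $V$ excludes only a hyperplane. The theorem does not describe $u$ along the rays of $P\cup Z$.

The speed $4\sqrt3$ is the smallest group velocity of the stable oscillations of the soliton, in agreement with the formal theory of instability fronts of \cite{KaP}. A universal large time pattern is known for the modulational instability of the one-dimensional Schr\"odinger equation \cite{BM}. For KP-I, the large time asymptotics of small solutions without solitons is studied in \cite{DLP}, and global existence near a line soliton was proved in \cite{MST}.

The proof uses inverse scattering. The Green function which we start from, its logarithmic singularity and the auxiliary Jost solution go back to \cite{BPP,FP}, and the triangular scattering kernel is that of \cite{Zhou}. The new step is to write $\partial_x^{-1}u$ as the minimum of a quadratic form on a space of pairs of holomorphic functions. For large $(t,x,y)$ this space is a hyperplane in a fixed Hilbert space. We compute its equation by deforming contours, in the spirit of \cite{DZ}. The exponentially large terms produced by the instability appear only in this one linear equation, and no smallness is needed for them.

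Section 2 contains the proof. In Section 3 we discuss an example and some consequences.

\section{Proof of Theorem \ref{main}}

\subsection{The Jost solutions at the initial time}
We write $z=(x,y)$, $v=\eps\partial_xV$, $[f,g]=\int fvg\,dz$ and $\theta_0=px+ip^2y$. Let
$$e(p)=e^{\theta_0}\frac{p-\tanh x}{p+1},\quad e^*(p)=e^{-\theta_0}\frac{p+\tanh x}{p-1},\quad b=\frac{e^{iy}\sech x}{\sqrt2},\quad b^*=\bar b .$$
The functions $e,b$ are annihilated by $i\partial_y+\partial_x^2+Q$, and $e^*,b^*$ by its transpose. Note that $e(1)=b/\sqrt2$ and that $e^*$ has residue $\sqrt2\,b^*$ at $p=1$.

Fix $k_1\in\{j/8:\ j\in\mathbb Z,\ |j|\le4\}$ and slit the half-plane $\re p\ge0$ along $\gamma=[ik_1,1]$. We call $ik_1$ the foot of the slit. The indices $+$ and $-$ denote values on its upper and lower sides. Let $\LL=\R\cup\{*\}$, with the measure $dk/2\pi+\delta_*$, ordered by inserting the point $*$ at $k_1$. Put $E(k)=e(ik)$, $E(*)=b$ and $E^*=\bar E$.

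The propagator of $i\partial_y+\partial_x^2+Q$ has kernel $\int_\LL E\otimes E^*$. Multiplying it by $i1_{y<y'}$ and by $-i1_{y>y'}$ gives the advanced and retarded Green functions $G_a$ and $G_r$, which are adjoint to each other. We define
$$G(p)=G_a-\frac1{2\pi}\int_p^{i\infty}e(q)\otimes e^*(q)\,dq,$$
the path lying in the slit half-plane. By the residue theorem,
\begin{equation}\label{Gaxis}
G(ik)=G_a-i\int_{\lambda>k}E\otimes E^*\,d\lambda=G_r+i\int_{\lambda<k}E\otimes E^*\,d\lambda .
\end{equation}
Moreover
$$G(p)=G_0(p)+\ell(p)\,b\otimes b^*,\qquad \ell(p)=\frac1{2\pi}\log(p-1),$$
where $G_0$ is holomorphic for $\re p>-1$ and does not depend on $k_1$. The Jost solutions are
$$\JP=(1+Gv)^{-1}e,\quad \Jp=(1+Gv)^{-1}b,\quad \JP^*=e^*(1+vG)^{-1},\quad \Jp^*=b^*(1+vG)^{-1}.$$
We add an index $0$ when $G$ is replaced by $G_0$.

\begin{lem}\label{jost}
For small $\eps$, the Jost solutions exist for $\re p\ge0$, $|p|\ge3$, and those with index $0$ exist for $\re p\ge0$, $|p|\le4$. They are holomorphic in $p$, except for the pole of $\JP_0^*$ at $1$. For every $M$, the functions $e^{-\theta_0}\JP-1$ and $e^{\theta_0}\JP^*-1$ are $O(|p|^{-3/4})$ in $C^M_{loc}(\R^2)$.
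\end{lem}

\begin{proof}
We have $G(p)=-\frac1{2\pi}\int_p^{\pm i\infty}e\otimes e^*\,dq$, where $\pm$ is the sign of $y-y'$. For $|p|\ge3$ we take the vertical half-line from $p$, and replace its intersection with $\{|q|<3\}$ by an arc of $\{|q|=3,\ \re q\ge0\}$. On this path $e^{\theta_0(q)-\theta_0(p)}$, evaluated at $z-z'$, is bounded for $z,z'$ in a compact set.

The kernel of $g_p=e^{-\theta_0(p)}G(p)e^{\theta_0(p)}$ is a finite sum of terms $A(x)B(x')h_p(z-z')$, with $A,B$ smooth. On compact sets, van der Corput's lemma gives $|h_p(z)|\lesssim|y|^{-1/2}$ uniformly in $p$. Thus $1+g_pv$ is invertible on $C^0(\operatorname{supp}v)$ for small $\eps$. Differentiating the integral equation gives, by induction, uniform bounds on $e^{-\theta_0}\JP$ in every $C^M_{loc}$.

When $g_p$ acts on a test function, we integrate by parts twice in $x'$ and once in $y'$. This produces the factor $\langle q-p\rangle^{-2}\langle q^2-p^2\rangle^{-1}$, whose integral along the path is $O(|p|^{-1}\log|p|)$. The estimate follows, and $\JP^*$ is treated in the same way. Finally, for $|p|\le4$, $G_0(p)-G(3)$ has a smooth kernel.
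\end{proof}

Let $\D=\{|p|<3,\ \re p>0\}$ and
$$s=[b^*,\Jp_0],\quad a_0=[e^*,\Jp_0],\quad \beta=[b^*,\JP_0],\quad \Delta=1+\ell s,\quad h=\ell/\Delta .$$
We have $s(1)=\frac\eps4\int Q\,\partial_xV+O(\eps^2)$, so that $s(1)$ is small and nonzero. Also $\beta(1)=s(1)/\sqrt2$, and $a_0$ has residue $\sqrt2\,s(1)$ at $1$. On $\partial\D$ we have $\Delta=1+O(\eps)$.

A zero of $\Delta$ satisfies $|p-1|\le e^{-c/|\eps|}$. In this region the equation $\ell=-1/s(1+e^{2\pi\ell})$ is a contraction on a half-strip $|\im\ell|\le1$. Hence, taking all the slits together, $\Delta$ has at most one zero. It is simple, and we denote it by $p_0$.

We call a \emph{pair} two holomorphic functions $(\Psi_0,\ph_0)$ on $\D$ which solve the first equation below. A \emph{dual pair} $(\Psi_0^*,\ph_0^*)$ solves the second one, and $\Psi_0^*$ is allowed a simple pole at $1$:
\begin{equation}\label{ode0}
2\pi\ph_0'=\frac{s\ph_0}{p-1}-a_0\Psi_0,\qquad 2\pi(\ph^*_0)'=\frac{s\ph_0^*}{p-1}-\beta\Psi_0^* .
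\end{equation}
In particular $\ph_0(1)=\sqrt2\,\Psi_0(1)$, and $\Psi_0^*$ has residue $\sqrt2\,\ph_0^*(1)$. To such pairs we associate, on the slit half-disc,
\begin{equation}\label{phys}
\Psi=\Psi_0-h\beta\ph_0,\quad \ph=\ph_0/\Delta,\quad \Psi^*=\Psi_0^*-ha_0\ph_0^*,\quad \ph^*=\ph_0^*/\Delta .
\end{equation}

Since $G_0'=\frac1{2\pi}e\otimes e^*-\ell'b\otimes b^*$, the Jost solutions satisfy \eqref{ode0}. They satisfy \eqref{phys} because $G-G_0$ has rank one. Pairing \eqref{ode0} with $b^*$ gives $s'=\ell's^2-a_0\beta/2\pi$. From this we obtain by direct differentiation, for any pair and any dual pair,
\begin{gather}
\ph'=-\frac{a\Psi}{2\pi},\qquad a:=\frac{a_0}{\Delta}=[e^*,\Jp],\label{ode}\\
\frac{\Psi\Psi^*}{2\pi}=\Omega+(h\ph_0\ph_0^*)',\qquad \Omega:=\frac{\Psi_0\Psi_0^*}{2\pi}-\ell'\ph_0\ph_0^* .\label{exact}
\end{gather}
The function $\Omega$ is holomorphic at $1$. The function $a$ of the theorem is that of \eqref{ode}, with $k_1=0$.

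Set $\ph_*=\ph_+(ik_1)$ and $\ph^*_*=\ph^*_-(ik_1)$. Since $\ell_+-\ell_-=i$, the jump of $h\ph_0\ph_0^*$ at the foot is $i\ph_*\ph_*^*$. Therefore
\begin{equation}\label{res}
I(\Psi\Psi^*)=\ph_*\ph_*^*,\qquad\text{where } I(w)=\frac1{2\pi i}\oint_{\partial\D}w\,dp .
\end{equation}
We denote by $F$ the function on $\LL$ equal to $\Psi(ik)$ on $\R$ and to $\ph_*$ at $*$. We define $F^*$ in the same way, and write $\JF,\JF^*$ in the case of the Jost solutions.

\begin{lem}\label{kernel}
Let $T(\lambda,\lambda')=-i1_{\lambda'>\lambda}[\JF^*(\lambda'),E(\lambda)]$, and define $S$ by $1+S=(1+T)^\dagger(1+T)$ on $L^2(\LL)$. Then $\overline{\JF^*}=(1+S)\JF$. Moreover, counting $*$ as $0$, we have for every $M$
\begin{equation}\label{Sbound}
|T(k,k')|+|S(k,k')|\le C_M|\eps|\,\langle k\rangle^{-3/4}\langle k-k'\rangle^{-M}\langle k^2-k'^2\rangle^{-M}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{jost}, $[\JP^*(ik'),e(ik)]$ is the Fourier transform, at $(k'-k,k^2-k'^2)$, of $v$ times a function which is $1+O(\langle k\rangle^{-3/4}+\langle k'\rangle^{-3/4})$ in every $C^M$. The transform of $v=\eps\partial_xV$ contains the factor $k-k'$, and $|k-k'|\lesssim\langle k\rangle^{-1}\langle k-k'\rangle^2\langle k^2-k'^2\rangle$. This gives the bound for $T$ on $\R^2$. The entries involving $*$ decay rapidly, by integration by parts. The bound is stable under adjoints and products.

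Let $R=(1+Gv)^{-1}$. The derivative of $R(ik')$ in $k'$ is $-\frac i{2\pi}\JP\,[\JP^*,\cdot\,]$, and its jump at the foot is $-i\Jp_*[\Jp_*^*,\cdot\,]$. It tends to $(1+G_av)^{-1}$ on smooth functions as $k'\to+\infty$. Integrating from $\lambda$ to $+\infty$, we get
$$(1+G_av)^{-1}E=(1+T)\JF .$$
On the other hand, the second formula in \eqref{Gaxis} gives $\JF^*(1+vG_r)=(1+T)^tE^*$, where ${}^t$ denotes the transpose on $\LL$. Since $E^*(1+vG_r)^{-1}$ is the complex conjugate of $(1+G_av)^{-1}E$, the result follows.
\end{proof}

From now on $\eps$ is fixed, so small that $\|T\|\le1/2$. Let $S_\theta$ be the operator with kernel $e^{-\theta(\lambda)}S(\lambda,\lambda')e^{\theta(\lambda')}$, where $\theta(\lambda)$ means $\theta(ik)$ on $\R$ and $0$ at $*$. We define $T_\theta$ similarly. Let $\one$ be the indicator function of $\R\subset\LL$, and
$$\varrho(t,z)=\|S_\theta\one\|+|\langle S_\theta\one,\one\rangle|+\|S_\theta(1+ik)^{-1}\| .$$

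By \eqref{Sbound}, the kernel $S$ belongs to $L^1$, $L^2$ and $L^2_kL^1_{k'}$, even after multiplication by powers of $k-k'$ and $k^2-k'^2$. Also, $\int|S(k,k+\zeta)|\,dk\lesssim|\zeta|^{-1/4}\langle\zeta\rangle^{-2}$. Plancherel's theorem in $x$ then gives
\begin{equation}\label{rho1}
\sup_{t,y}\|\varrho\|_{L^2_x}<\infty .
\end{equation}
By van der Corput's lemma and density, $\int w\,e^{\theta(ik)}dk\to0$ as $t\to\infty$, uniformly in $z$ and for $w$ in compact subsets of $L^1$. Approximating $S$ by kernels of finite rank, we deduce that
\begin{equation}\label{rho2}
\varrho\to0,\qquad \|S_\theta w\|\to0\qquad\text{as }t\to\infty,
\end{equation}
uniformly in $z$ and for $w$ in compact subsets of $L^2(\R)$.

\subsection{A minimization formula}
We denote by $H^2(\cdot)$ the Hardy--Smirnov space of a domain. We write simply $H^2$ for that of the right half-plane, with the measure $dk/2\pi$.

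Fix $(t,z)$. A pair is \emph{admissible} if $\Psi_0\in H^2(\D)$, if $\Psi$ extends holomorphically to $\D^c:=\{\re p>0,\ |p|>3\}$, and if
$$f:=e^{-\theta}\Psi\in n+H^2(\D^c)\qquad\text{for some }n\in\C .$$
We then extend $\ph$ to $\D^c$ by \eqref{ode}. The space $\cA$ of admissible pairs does not depend on $k_1$. Admissible dual pairs are defined in the same way, with $f^*=e^\theta\Psi^*$. For a pair of $\cA$ we put $\Phi=(f|_{i\R}-n,\ph_*)\in L^2(\LL)$ and, when $n=1$,
$$\cQ=\|\Phi\|^2+\langle S_\theta(\one+\Phi),\one+\Phi\rangle-2\re I(f).$$

\begin{prop}\label{var}
The minimum $W(t,z)$ of $\cQ$ over the admissible pairs with $n=1$ is attained, and does not depend on $k_1$. It is smooth in $z$, with derivatives continuous in $(t,z)$. The function $u=2W_x$ solves \eqref{KP} in the sense of distributions, and $u(0)=Q+v$.
\end{prop}

\begin{proof}
\emph{A Riemann--Hilbert problem.} We look for an admissible pair and an admissible dual pair, both with $n=1$, such that
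\begin{equation}\label{RH}
\overline{F^*}=(1+S)F .
\end{equation}
The equations \eqref{ode0} have a regular singular point at $1$, whose exponent $s(1)/2\pi$ is not an integer. Hence $\Psi_0$ determines $\ph_0$ and $\Psi_0^*$ determines $\ph_0^*$. These maps are compact from the Hardy space into $C(\overline\D)$.

Let $m$ be equal to $e^{-\theta}\Psi_0$ in $\D$ and to $f$ in $\D^c$. In the left half-plane, let $m(p)$ be the conjugate of the corresponding dual function at $-\bar p$. Then $m-1$ is the sum of a simple pole at $-1$ and of the Cauchy integral of an $L^2$ density on $i\R\cup\{|p|=3\}$. By \eqref{phys} and \eqref{RH}, the density is a compact affine function of the density and of the residue. The component $*$ of \eqref{RH} is one more scalar equation. Thus the problem is Fredholm of index $0$.

Take any admissible pair, with the notation $f_1,n_1,\Phi_1$, and a solution of \eqref{RH} with common normalization $n$. Cauchy's theorem in $\D^c$ gives
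$$\int_\R(f_1-n_1)(f^*-n)\,\frac{dk}{2\pi}=-I\big((f_1-n_1)(f^*-n)\big).$$
With \eqref{res} and \eqref{RH}, this becomes
\begin{equation}\label{orth}
\langle\Phi_1,\Phi+S_\theta(n\one+\Phi)\rangle=n_1I(f^*)+nI(f_1).
\end{equation}
If $n=0$, we take $\Phi_1=\Phi$. Since $1+S>0$, we obtain $F=F^*=0$, and both pairs vanish. So the problem has a unique solution, with the regularity in $(t,z)$ stated for $W$.

For $n=1$ and $n_1=0$, \eqref{orth} is the Euler--Lagrange equation of the convex functional $\cQ$. The solution is therefore the minimizer. Taking $\Phi_1=\Phi$ in \eqref{orth} and using Cauchy's formula for $m$, we find
\begin{equation}\label{m1}
W=\langle S_\theta(\one+\Phi),\one\rangle+\overline{I(f^*)}-I(f)=-\lim_{p\to+\infty}p\,(m-1).
\end{equation}

\emph{Independence of $k_1$.} Let $\widetilde\Phi=\Phi+T_\theta(\one+\Phi)$. Expanding the square and using Cauchy's theorem, we get
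$$\cQ=\|\widetilde\Phi\|^2+2\re\lim_{R\to\infty}\int_\R\widetilde\Phi(k)\,\frac R{R+ik}\,\frac{dk}{2\pi}.$$
It thus suffices to check that $(1+T)F$ does not depend on $k_1$. We apply \eqref{exact} with the dual pair $([\JP_0^*,E(\lambda)],[\Jp_0^*,E(\lambda)])$. For $\lambda=k\in(-3,3)$ this gives
$$(1+T)F(k)=\Psi_0(ik)-\int_{ik}^{3i}\Omega\,dp+C,$$
where $C$ only involves values at $ik'$ with $k'\ge3$. None of these terms depends on $k_1$. The case $|k|\ge3$ is similar. For $\lambda=*$ we get $\ph_0(ik_1)-\int_{ik_1}^{3i}\Omega\,dp+C$, which is independent of $k_1$ because in this case $\ph_0'+\Omega=0$ by \eqref{ode0}.

\emph{The equation.} We use the dressing argument of \cite{ZM}. Assume first that $T$ is truncated to a compact set. Then $m$ is holomorphic at infinity and smooth in $(t,z)$. Apart from the normalization, the conditions imposed on $(\Psi,\ph,\overline{\Psi^*},\overline{\ph^*})$ are linear and do not involve $(t,z)$. By \eqref{m1}, the operator $i\partial_y+\partial_x^2+u$ maps the solution to a solution with $n=0$, that is to zero. The same is true of $\partial_t+4\partial_x^3+6u\partial_x+q$, if $q(t,z)$ is chosen so as to cancel the term of order $p^0$.

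The commutator of these two operators is a differential operator in $x$ which annihilates $e^\theta m$ for all large $p$. Hence it vanishes, and this is \eqref{KP}. When the truncation is removed, $W$ and its $z$-derivatives converge locally uniformly, by \eqref{Sbound} and the Fredholm equation. Thus \eqref{KP} holds in general.

At $t=0$, Lemmas \ref{jost} and \ref{kernel} show that the Jost solutions solve the Riemann--Hilbert problem. Hence $im_y+m_{xx}+2pm_x+(Q+v)m=0$. Letting $p\to+\infty$ in the sense of distributions gives $2W_x=Q+v$.
\end{proof}

\subsection{The admissible pairs for large $(t,x,y)$}
Let $D$ be the bounded open set enclosed by $P$ and $\overline\Gamma$. In $D$ we have $0<\alpha<1$, and
$$\re\theta(p_*)=8t\alpha^3>\re\theta(1)=x-4t .$$
We define $Z$ to consist of $(12,0)$, of the point $(X,Y)$ where $\theta'(p_0)=0$ if $p_0$ exists, and of the points of $\overline D$ where $a_0(p_*)=0$. This set is finite, because $a_0$ is meromorphic near $\overline\D$ and has a pole at $1$.

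Put $N=t+|x|+|y|$, $\rho=1/N$ and $\sigma=1/\log N$. We let $N\to\infty$ in one of the following regimes:
\begin{itemize}
\item[{\bf(I)}] $t$ stays in a bounded interval $[0,t_0]$;
\item[{\bf(II)}] $(X,Y)$ stays in a small neighbourhood of a point $(X_0,Y_0)\notin P\cup Z$.
\end{itemize}
In both cases $|\theta'(1)|\gtrsim N$ and $|\theta'(p_0)|\gtrsim N$. Constants may now depend on $\eps$ and on the regime. We treat $y\ge0$. For $y<0$ one reflects all the contours in the real axis, and uses $\ph_-(ik_1)=(1+O(\eps))\ph_*$ in place of $\ph_*$.

We first choose the slit. For $k_1\le0$, let $\psi(\nu)$ be the value of $\re\theta$ at the point of $\gamma$ with real part $\nu$:
$$\psi(\nu)=\nu x+2y|k_1|\nu(1-\nu)+12tk_1^2\nu(1-\nu)^2-4t\nu^3 .$$
This function is concave on $[0,1]$, and
$$\psi'(0)=x+2y|k_1|+12tk_1^2,\qquad \psi'(1)=x-12t-2y|k_1| .$$
Among the five values $k_1\le0$, at most three cancel one of these polynomials, and at most one slit meets $p_0$. By compactness we can choose $k_1$ so that $\gamma$ avoids $p_0$ and $|\psi'(0)|,|\psi'(1)|\gtrsim N$. Then either $|\psi'|\gtrsim N$ on $[0,1]$, or $\psi$ has its maximum away from the end points, with $\psi''\lesssim-N$ near it.

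For an admissible pair we decompose, on the imaginary axis,
$$f=g+f_c,\qquad g=n+f_0,\quad f_0\in H^2,\quad f_c\perp H^2 .$$
We use $(n,f_0,\ph_*)\in\mathcal H:=\C\times H^2\times\C$ as coordinates on $\cA$.

\begin{lem}\label{apriori}
For large $N$, every admissible pair with $\|(n,f_0,\ph_*)\|\le1$ satisfies
$$\|f_c\|_{L^2(i\R)}+|I(f)|\lesssim\rho^{1/2},$$
and, on the circle $|p-1|=\rho$,
\begin{equation}\label{circle}
\ph=e^{\theta(1)}\big(\sqrt2\,g(1)+O(\sigma|g(1)|+\rho^{1/2})\big).
\end{equation}
\end{lem}

\begin{proof}
In the disc $|p-1|<\rho$ we replace $\ell$ by the constant $\frac1{2\pi}\log\rho$ in the definitions of $\Delta,h,\Psi,\ph,a$, and mark the new functions with an index $\rho$. The modified function $f$ has a jump $j$ on the contour $\Sigma$ formed by the circle and by the part $\gamma'$ of $\gamma$ outside it. It may also have a simple pole at $p_0$. Thus
$$f=g+\mathcal Cj+\frac r{p-p_0},$$
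where $\mathcal C$ is the Cauchy integral on $\Sigma$, and the last two terms form $f_c$. The operator $\mathcal C$ is bounded from $L^2(\Sigma)$ to $L^2$ of any line or circle, uniformly in $\rho$.

Fix a small $c_1>0$. Let $J_1$ be the $L^2$ norm of $j$ on $\Sigma\cap\{|p-1|\le c_1\}$. Let $J_2$ be the sum of $|r|$ and of the $L^2$ norm of $j$ on the rest of $\Sigma$. Put
$$\mu=|g(1)|+\rho^{1/2}+\rho^{-1/2}J_1+J_2 .$$
By \eqref{phys} and the behaviour of $\Delta$ near $1$,
\begin{equation}\label{jump}
|j|\lesssim\frac{|\ph e^{-\theta}|}{1+|\log|p-1||}\ \text{ on }\Sigma,\qquad \rho|a|\lesssim\sigma\Big(\frac\rho{|p-1|}\Big)^{3/4}\ \text{ for }\rho\le|p-1|\le c_1 .
\end{equation}

\emph{The pole.} By \eqref{ode}, $ae^\theta f$ has no residue at $p_0$, where $a$ has a simple pole. Hence $r\,(\theta'(p_0)+O(1))=-(g+\mathcal Cj)(p_0)$, and $|r|\lesssim\rho(1+J_1+J_2)$.

\emph{The disc.} There $\theta-\theta(1)$ is bounded. The quadratic mean of $f$ on the circle is $O(\mu)$, and $f(1)=g(1)+O(\rho^{-1/2}J_1+J_2)$. The equation \eqref{ode0} becomes
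$$2\pi(p-1)\ph_\rho'=\frac s{\Delta_\rho}\ph_\rho-(p-1)a_\rho\Psi_\rho ,$$
and both coefficients on the right are $O(\sigma)$. The right-hand side vanishes at $1$, where $\ph_\rho=\sqrt2\,\Psi_\rho$. Dividing by $p-1$ and integrating, we get on the closed disc
\begin{equation}\label{disc}
\ph_\rho=e^{\theta(1)}\big(\sqrt2f(1)+O(\sigma\mu)\big).
\end{equation}
On the circle $\ph=(1+O(\sigma))\ph_\rho$, so the same formula holds for $\ph$.

\emph{The slit.} We integrate \eqref{ode} along the upper side of $\gamma'$ in the direction in which $\psi$ increases, starting from the foot or from the circle. By the properties of $\psi$,
$$|\ph e^{-\theta}|(p)\lesssim\mu e^{-cN|p-1|}+e^{-cN\re p}+\int_{\gamma'}K(p,q)\,|af|(q)\,|dq| .$$
Here $K=e^{-cN|p-q|}$ if $|p-1|\le c_1$, and $K=e^{-cN|p-q|^2}$ otherwise. These two kernels define operators of norm $O(\rho)$ and $O(\rho^{1/2})$ on $L^2$.

For $|q-1|\le c_1/2$, the function $f$ is the sum of $g(1)+O(|q-1|+J_2)$ and of a term of norm $O(J_1)$ in $L^2$. On the rest of $\gamma'$ its $L^2$ norm is $O(1+J_1+J_2)$. Hence, by \eqref{jump},
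$$\rho\|af\|_{L^2(\gamma')}\lesssim\sigma\rho^{1/2}\mu+\rho(1+J_1+J_2).$$
Using \eqref{jump} again, we obtain
$$J_1\lesssim\sigma\rho^{1/2}\mu+\rho(1+J_1+J_2),\qquad J_2\lesssim\rho^{1/2}(1+J_1+J_2)+e^{-cN}\mu .$$
Since $\sigma\to0$, it follows that
\begin{equation}\label{J}
\mu\lesssim|g(1)|+\rho^{1/2},\qquad \rho^{-1/2}J_1+J_2\lesssim\sigma|g(1)|+\rho^{1/2},\qquad J_1+J_2\lesssim\rho^{1/2}.
\end{equation}
As $\|f_c\|+|I(f)|\lesssim J_1+J_2$, the lemma follows from \eqref{disc} and \eqref{J}.
\end{proof}

We now find the relation which links $\ph_*$ to $g$. Let $k_0=2$ in regime (I) and $k_0=Y/12$ in regime (II). Set
$$A_1=\sqrt2\,e^{\theta(1)},\qquad A_*=\frac{a(p_*)e^{\theta(p_*)}}{\sqrt{48\pi\alpha t}},\qquad \Lambda(g)=\frac1{2\pi}\int_{ik_1}^{ik_0}ae^\theta g\,dp .$$
This value of $A_*$ is used in regime (II) when $(X_0,Y_0)\in D\cup\Gamma$. In all other cases we put $A_*=0$. Since $[\JP^*(ik),b]=a(ik)$ is $O(\eps)$ and decays rapidly, $\Lambda$ has norm $O(\eps)$. We define on $\mathcal H$
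$$\lambda^0=\ph_*-\Lambda(g)-A_1g(1)-A_*g(p_*).$$

\begin{lem}\label{constraint}
Under the assumptions of Lemma \ref{apriori},
$$|\lambda^0|\lesssim\rho^{1/2}+|A_1|\big(\sigma|g(1)|+\rho^{1/2}\big)+\rho^{1/4}|A_*| .$$
\end{lem}

\begin{proof}
By \eqref{ode}, we have $\ph_*=\ph(p_1)+\frac1{2\pi}\int ae^\theta f\,dp$, where the path goes above the slit from the foot to a point $p_1$ of the circle. The term $\ph(p_1)$ is given by \eqref{circle}. If $p_0$ is close to one of the segments used below, we go round it along a small arc, which does not affect the estimates.

Call a segment issued from the circle descending if $\re\theta\le\re\theta(1)-cN|p-1|$ on it. By \eqref{jump}, \eqref{J} and the Cauchy--Schwarz inequality, such a segment contributes $O(|A_1|\sigma\mu)$.

Suppose first that $x\ge N/2$ in (I), or that $X_0>12$ in (II). We use $[ik_1,0]$ and the descending segment $[0,1-\rho]$. The integrals on the axis are $O(1)$ while $|A_1|\ge e^{cN}$, and the claim follows.

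In the other cases we follow the axis up to $ik_0$, then the horizontal line up to $1+ik_0$, and then the vertical line down to the circle. The first part gives $\Lambda(g)+O(\rho^{1/2})$.

The vertical part is descending if $y\gtrsim N$, because $\re\theta(1+ik)-\re\theta(1)=-2yk+12tk^2$. The remaining possibilities are $x\le-N/2$ in (I), and $Y_0=0$, $X_0<12$, $X_0\ne0$ in (II). Then, on the part of the path where $\re p\ge1-c$, the function $e^\theta$ is exponentially small compared with $1$ if $x<0$, and with $|A_*|$ if $x>0$. This part is negligible, and we may move it so that it stays outside the disc.

It remains to study the horizontal part. In (I), and in (II) when $Y_0^2>12X_0$, we have $\re\theta\le C-cN\re p$ on it, and its contribution is $O(\rho^{1/2})$. In (II) we have
$$\theta(\nu+ik_0)=\theta(ik_0)+t\big((X-Y^2/12)\nu-4\nu^3\big).$$
If $Y_0^2\le12X_0$ and $(X_0,Y_0)\notin\overline D$, the contribution is exponentially small compared with $|A_1|$. If $(X_0,Y_0)\in D\cup\Gamma$, the real exponent has a nondegenerate maximum at $\nu=\alpha$, with second derivative $-24\alpha t$. Laplace's method shows that $g$ contributes $A_*(g(p_*)+O(\rho^{1/2}))$. By \eqref{J} and the Cauchy--Schwarz inequality, $f-g$ contributes $O(\rho^{3/4}e^{\re\theta(p_*)})=O(\rho^{1/4}|A_*|)$.
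\end{proof}

Let $B$ be the compression of $1+S_\theta$ to $H^2\times\C\subset L^2(\LL)$. It satisfies $B\ge1/4$ and $B=1+O(\eps)$.

\begin{prop}\label{formula}
In both regimes, all the $z$-derivatives of $W$ are bounded. Moreover, let $\lambda^1=n\lambda_n+\langle(f_0,\ph_*),\omega\rangle$ be a linear form on $\mathcal H$ such that $|\lambda_n|\lesssim\|\omega\|$. Assume that $|\lambda^1|\le\delta\|\omega\|\,\|(n,f_0,\ph_*)\|$ on $\cA$, with $\delta$ small. Then
\begin{equation}\label{W}
W=\frac{|\lambda_n|^2}{\langle B^{-1}\omega,\omega\rangle}+O(\delta+\rho^{1/2}+\varrho).
\end{equation}
One can take $\lambda^1=\lambda^0$, with $\delta=O(\sigma)$.
\end{prop}

\begin{proof}
The last assertion follows from Lemma \ref{constraint}, since for $\lambda^0$ the norm $\|\omega\|$ is comparable to $1+|A_1|+|A_*|$.

We claim that $\cA$ is a hyperplane of $\mathcal H$. As in the proof of Proposition \ref{var}, the function equal to $e^{-\theta}\Psi_0$ in $\D$ and to $f$ in $\D^c$ can be written $\tilde g+\mathcal C\tilde\jmath$. Here $\tilde g\in\C+H^2$, and $\tilde\jmath$ is a density on the half-circle. Admissibility is an equation $\tilde\jmath=\mathcal J(\tilde g,\tilde\jmath)$ with $\mathcal J$ compact. Also $g-\tilde g$ is a compact function of $(\tilde g,\tilde\jmath)$. Hence the map
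$$(\tilde g,\tilde\jmath)\mapsto(\tilde\jmath-\mathcal J(\tilde g,\tilde\jmath),\,g,\,\ph_*)$$
is Fredholm of index $-1$. It is injective by \eqref{J} and homogeneity. So $\cA$ is the kernel of a linear form $\lambda$ on $\mathcal H$, and $\lambda\neq0$ by Lemma \ref{constraint}.

After normalization, $\lambda$ and $\lambda^1$ differ by $O(\delta)$. By Lemma \ref{apriori}, on bounded subsets of $\cA\cap\{n=1\}$ we have
$$\cQ=\langle B(f_0,\ph_*),(f_0,\ph_*)\rangle+O(\rho^{1/2}+\varrho).$$
The minimizers are bounded because $|\lambda_n|\lesssim\|\omega\|$. Minimizing the main term on $\{\lambda^1=0,\ n=1\}$ gives \eqref{W}.

Finally, move $z$ by a complex vector of length at most $1$, keeping the contours and $p_*$ fixed. On the bounded region where the previous estimates take place, this changes $\theta$ by a bounded holomorphic function. Hence Lemmas \ref{apriori} and \ref{constraint} remain true, with $A_*$ still proportional to $e^{\theta(p_*)}$. The Fredholm map above is holomorphic in $z$.

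Normalize $\lambda$ by its value on the vector $(0,\omega/\|\omega\|)$ attached to $\lambda^0$ at the centre. Then $\lambda$ is holomorphic and bounded on a ball of fixed radius. The same holds for $f_c$ and $I(f)$, viewed as linear maps on $\ker\lambda$. By Cauchy's inequalities their derivatives are bounded. The derivatives of $S_\theta$, $S_\theta\one$ and $\langle S_\theta\one,\one\rangle$ for real $z$ are bounded by \eqref{Sbound}. Thus $W$ is the minimum of a uniformly coercive quadratic function whose coefficients have bounded derivatives, and it has bounded derivatives.
\end{proof}

\subsection{Identification of the solution}
Let $w=W-1-\tanh(x-4t)$, so that $u-Q(x-4t)=2w_x$. We use regime (I). By Propositions \ref{var} and \ref{formula}, $w$ and its $z$-derivatives are bounded on $[0,t_0]\times\R^2$.

For large positive $x$, Lemma \ref{constraint} allows us to take $\lambda^1=g(1)$, with $\delta\lesssim e^{-x}+\rho^{1/2}$. Then $\omega=((1+p)^{-1},0)$, $\|\omega\|^2=1/2$, and \eqref{W} gives $W=2+O(\delta+\varrho)$. For large negative $x$ we take $\lambda^1=\ph_*-\Lambda(g)$, with $\delta\lesssim e^{x}+\rho^{1/2}$. In this case $\lambda_n=-\Lambda(1)=O(\rho^{1/3})$ by van der Corput's lemma. Hence
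$$|w|\lesssim\langle x\rangle^{-1/3}+\varrho ,$$
where $\varrho$ is summed over the finitely many values of $k_1$. With \eqref{rho1}, this shows that
$$w/\varpi\in L^\infty([0,t_0];L^2(\R^2)),\qquad \varpi^2=\langle x\rangle^{3/4}+y^2 .$$
In particular $w(0)=\eps V/2$, since no nonzero function of $y$ alone belongs to $\varpi L^2$.

Let $U=3(u+Q(x-4t))$, and consider the linear equation
\begin{equation}\label{lin}
\chi_t+\chi_{xxx}-3\partial_x^{-1}\chi_{yy}+U\chi_x=0 .
\end{equation}
By \eqref{KP}, $w$ solves the equation obtained by applying $\partial_x^2$ to \eqref{lin}. Since $U$ has bounded derivatives, the energy method solves \eqref{lin} in $C([0,t_0];H^\infty)$, forward and backward in time. Let $\tilde w$ be the solution with datum $\eps V/2$. We shall prove that $w=\tilde w$.

Let $\chi$ solve \eqref{lin} with $\chi(t_1)\in C_c^\infty$. Then $\phi=\chi_x$ solves the adjoint equation
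$$\phi_t+\phi_{xxx}-3\chi_{yy}+(U\phi)_x=0 .$$
We have $|\partial_x\varpi^2|\lesssim1$, $|\partial_y\varpi^2|\lesssim\varpi$ and
$$\int\varpi^2\chi_x\chi_{yy}=\int\tfrac12(\varpi^2)_x\chi_y^2-(\varpi^2)_y\chi_x\chi_y .$$
An energy estimate, with truncated weights, therefore bounds $\varpi\phi$ in $L^2$, and in the same way $\varpi\phi_x$.

Let $\Pi_R$ be a smooth cut-off to the $x$-frequencies larger than $1/R$. The weight $\varpi^2$ is a Muckenhoupt $A_2$ weight in $x$, uniformly in $y$. So $\Pi_R$ tends strongly to the identity on $L^2(\varpi^2dz)$. We may test the equation of $w-\tilde w$ with $\partial_x^{-2}\Pi_R\phi$, and we find
$$\frac d{dt}\int(w-\tilde w)\,\Pi_R\phi=\int(w-\tilde w)\big((U\Pi_R\phi)_x-\Pi_R(U\phi)_x\big).$$
The right-hand side is bounded and tends to $0$ as $R\to\infty$. Hence $\int(w-\tilde w)(t_1)\,\chi_x(t_1)=0$. Thus $(w-\tilde w)(t_1)$ depends only on $y$, and so it vanishes.

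We have proved that $u-Q(x-4t)\in C([0,\infty);H^\infty)$. Uniqueness in the class of the theorem follows from the usual $L^2$ estimate for the difference of two solutions.

\subsection{End of the proof}
We now use regime (II). We apply \eqref{W} with $\lambda^1=\lambda^0$, and its error tends to $0$ by \eqref{rho2}. Recall also that $\Lambda$ tends to $0$ on constants and on compact subsets of $H^2$. Since $W_{xx}$ is bounded, an asymptotic formula for $W$ can be differentiated once in $x$, provided that its main term has a bounded second derivative.

If $X_0<\min(4,Y_0^2/12)$, then $A_*=0$, $A_1\to0$ and $\lambda_n\to0$. Hence $W\to0$.

In the other cases, except on $L$, the sum $|A_1|+|A_*|$ grows exponentially. The terms $\ph_*$ and $\Lambda$ in $\lambda^0$ are then negligible. The reproducing kernel of $H^2$ at $q$ is $(p+\bar q)^{-1}$, and by \eqref{rho2} $B$ acts on these kernels as the identity, up to $o(1)$. We obtain
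\begin{equation}\label{tau}
W=\frac{|A_1+A_*|^2}\tau+o(1),\qquad \tau=\frac{|A_1|^2}2+\frac{|A_*|^2}{2\alpha}+2\re\frac{A_1\overline{A_*}}{1+\overline{p_*}} .
\end{equation}
In $D$, the term $A_*$ dominates and $W=2\alpha+o(1)$. To the right of $L\cup\Gamma$ we have $A_*=0$ and $W=2+o(1)$. Since $\partial_x\alpha=O(1/t)$, this proves (1).

Near $\Gamma$ we have $\partial_xA_1=A_1$. Because $\theta'(p_*)=0$, we also have $\partial_xA_*=(p_*+O(1/t))A_*$. Therefore \eqref{tau} reads $W=\partial_x\log\tau+o(1)$. Moreover,
$$\tau=\frac{|A_1A_*|}{\sqrt\alpha}\Big(\cosh\xi+\frac{2\sqrt\alpha}{|1+p_*|}\cos\eta\Big),$$
with $\xi,\eta$ as in the theorem. The second $x$-derivative of the logarithm of the first factor is $O(1/t)$. This proves (3).

Finally, let $(X_0,Y_0)\in L$. We keep $k_1$ fixed in the neighbourhood. Let $\omega_0\in H^2\times\C$ represent $\ph_*-\Lambda(f_0)$, and put
$$\kappa=\langle B^{-1}\omega_0,\omega_0\rangle=1+O(\eps).$$
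The scalar product of $B^{-1}\omega_0$ with $((1+p)^{-1},0)$ tends to $0$. Thus \eqref{W} gives
$$W=\frac{|A_1|^2}{\kappa+|A_1|^2/2}+o(1)=1+\tanh\big(x-4t-\tfrac12\log\kappa\big)+o(1).$$

It remains to see that $\kappa$ varies by $o(1)$ when $x$ varies in a bounded interval. We have
$$\kappa=\sup\Big\{2\re\Big(F(*)-\frac1{2\pi}\int_{ik_1}^{ik_0}aF\,dp\Big)-\langle(1+S)F,F\rangle:\ F\in e^\theta H^2\times\C\Big\}.$$
Here only the space depends on $x$, and it increases with $x$. The orthogonal difference of two such spaces is $e^\theta$ times a Paley--Wiener space of bounded width. The projection on this difference tends strongly to $0$ as $t\to\infty$, by the oscillatory integral estimate used for \eqref{rho2}. Since $S$ is compact, and $a1_{[k_1,k_0]}$ stays in a compact subset of $L^2$, the two suprema differ by $o(1)$.

Thus (2) holds with $d(t,y)=\frac12\log\kappa(t,4t,y)$ when $x-4t$ is bounded. For large $|x-4t|$ the value of $\kappa$ does not affect the formula for $W$. This completes the proof of Theorem~\ref{main}.

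\section{Examples}

\subsection{A local change of amplitude}
Take $V=V_1(x)V_2(y)$, with $\int V_1'Q\ne0$ and $\int V_2\ne0$. This corresponds to making the soliton slightly higher or lower along a bounded part of its crest. By \eqref{ode}, for fixed $p$,
$$a(p)=\frac\eps{\sqrt2\,(p-1)}\int_\R V_1'(x)\,(p+\tanh x)\,e^{-px}\sech x\,dx\int_\R V_2(y)\,e^{i(1-p^2)y}\,dy+O(\eps^2).$$
For $0<p<1$, the last integral is the Fourier transform of $V_2$ at the unstable wave number $1-p^2$. The positions of the lumps are thus read from the analytic continuation of the linear data to the complex point $p_*$. Solving $\xi=0$, we see that the crest of the chain lies at the distance
$$\frac{\log t}{2(1-\alpha)}+O(1)$$
behind the curve $t\Gamma$, in the $x$ direction.

\subsection{Other speeds}
The equation \eqref{KP} is invariant under $u\mapsto c^2u(c^3t,cx,c^2y)$. Theorem \ref{main} therefore applies to the line soliton of speed $4c^2$. The two ends of the broken soliton recede at the speed $4\sqrt3\,c$, and the tip of the arrowhead moves at the speed $12c^2$.

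\subsection{The distance to the soliton}
By part (1) of the theorem, $u$ tends to $0$ near $X=4$ for all but finitely many $|Y|<4\sqrt3$. Since $\int Q^2dx=16/3$, we get
$$\liminf_{t\to\infty}\frac1t\,\|u(t)-Q(\cdot-4t)\|_{L^2(\R^2)}^2\ge\frac{128}{\sqrt3}.$$
This lower bound does not depend on the size of the initial perturbation.

\begin{rem}
We expect that the rays of $Z$ carry isolated lumps or defects of the chain, and that $u$ tends to $0$ along the interior of $P$. We have not proved this. The compact support of $V$ is used to continue $a$ analytically up to $p_*$, and the pattern may be different for slowly decaying perturbations.
\end{rem}

\end{document}
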